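\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{\mathsf{poly}}
\newcommand{\ALG}{\mathsf{ALG}}
\newcommand{\Dyes}{\mathcal{D}_{YES}}
\newcommand{\Dno}{\mathcal{D}_{NO}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\be}{\mathbf{e}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\title{A $2^{\Omega(\sqrt{\log N})}$ Lower Bound for\\ Adaptive Monotonicity Testing on Posets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a $2^{\Omega(\sqrt{\log N \cdot \log(1/\eps)})}$ lower bound for adaptively testing whether a Boolean function on an $N$-element poset is monotone or $\eps$-far from monotone, for all $N^{-\Omega(1)}\le \eps\le 10^{-7}$. For constant $\eps$, the previous lower bounds for adaptive two-sided testers were at most logarithmic in $N$. Our result rules out testers with $\mathsf{polylog}(N)$ queries, a possibility that had been open since the work of Fischer et al.\ [STOC 2002]. It also rules out testers with $N^{o(1)}\cdot\poly(1/\eps)$ queries. The same bound holds for quantum testers and for posets whose Hasse diagrams have degree three.
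\end{abstract}

\section{Introduction}

\noindent\textbf{Monotonicity Testing.} Let $(\calP,\preceq)$ be a partially ordered set with $N$ elements. A function $f:\calP\to\{0,1\}$ is \emph{monotone} if $f(v)\le f(u)$ whenever $v\preceq u$. It is \emph{$\eps$-far} from monotone if it differs from every monotone function on at least $\eps N$ elements. An \emph{$\eps$-tester} knows $\calP$ and has query access to $f$. With probability at least $2/3$, it must accept if $f$ is monotone and reject if $f$ is $\eps$-far from monotone. Unless stated otherwise, testers may err on both sides and may be \emph{adaptive}, meaning that each query may depend on earlier answers.

On the most studied domains, the problem is easy relative to the size of the input. Lines, hypercubes and hypergrids all have testers with $\mathsf{polylog}(N)/\eps$ queries \cite{EKKRV,GGLRS,DGLRRS}.\medskip

\noindent\textbf{General Posets.} Fischer, Lehman, Newman, Raskhodnikova, Rubinfeld and Samorodnitsky \cite{FLNRRS} began the study of arbitrary posets. They showed that the problem is equivalent to several others, including testing whether an assignment satisfies a known 2-CNF formula and testing whether a set is a vertex cover of a known graph. They also gave a non-adaptive tester with $O(\sqrt{N/\eps})$ queries for every poset.

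In the other direction, \cite{FLNRRS} proved that \emph{non-adaptive} testers need $N^{\Omega(1/\log\log N)}$ queries on some posets. For real-valued functions, Yoshida \cite{Yos} recently raised the non-adaptive bound to $N^{1/2-\delta}$ for every constant $\delta>0$. Both proofs use Ruzsa--Szemer\'edi graphs, which are unions of many large induced matchings, and hide all violations of monotonicity in one of these matchings.\medskip

\noindent\textbf{Previous Results on Adaptive Testers.} Much less is known once the tester may adapt. An adaptive tester that reads $q$ bits can be simulated with $2^q$ non-adaptive queries, so the bound of \cite{FLNRRS} implies an adaptive bound of $\Omega(\log N/\log\log N)$. Large ranges give $\Omega(\log N)$, already on the line \cite{EKKRV,Fis}. For Boolean functions on the hypercube, a line of work \cite{BB,CWX,CCCPS} has reached $(\log N)^{1/2-\delta}$. To our knowledge, no superlogarithmic bound for constant $\eps$ was known on any poset. In particular, it was open whether adaptivity makes every poset testable with $\mathsf{polylog}(N)$ queries.

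Better Ruzsa--Szemer\'edi graphs would not by themselves answer this question. A graph on $N$ vertices decomposes into at most $N^2$ matchings, so the choice of a matching hides only $O(\log N)$ bits. A tester that learns these bits knows where to look for a violation.\medskip

\noindent\textbf{Our Contribution.} We answer the question in the negative.

\begin{theorem}\label{thm:constant}
Let $\eps\le 10^{-7}$ be a positive constant. For every sufficiently large $N$, there is an $N$-element poset on which every $\eps$-tester for monotonicity of Boolean functions makes $2^{\Omega(\sqrt{\log N})}$ queries.
\end{theorem}

The poset has height two. Monotonicity on such a poset says exactly that the lower elements of value $1$ and the upper elements of value $0$ form an independent set in a known bipartite graph. Theorem~\ref{thm:constant} therefore applies directly to testing independent sets, vertex covers and 2-CNF assignments.

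The bound grows as $\eps$ shrinks. It becomes polynomial in $N$ while $1/\eps$ is still a much smaller polynomial.

\begin{theorem}\label{thm:poly}
For every sufficiently small constant $\eta>0$ and every sufficiently large $N$, there is an $N$-element poset on which every $N^{-\eta}$-tester makes $N^{\Omega(\sqrt{\eta})}$ queries. Consequently, if all posets have $\eps$-testers with $O(N^{\beta}\eps^{-C})$ queries for constants $\beta\geq 0$ and $C\ge 1$, then $\beta=\Omega(1/C)$.
\end{theorem}

In Section~\ref{sec:ext} we extend both theorems to quantum testers and to Hasse diagrams of degree three. We do not determine the worst-case complexity: a gap remains between our bound and the $O(\sqrt{N/\eps})$ tester. Section~\ref{sec:barriers} shows that the exponent $\sqrt{\log N}$ is the limit of our approach.

The idea of the construction is as follows. A lower element of the poset holds a binary matrix, and each of many overlapping \emph{windows} of the matrix displays an \emph{item}. A sparse hidden set of items is \emph{marked}, and the element can have value $1$ only if it displays a marked item. An upper neighbor holds the same matrix with one window erased. It can have value $0$ only if none of the other windows can display a marked item, however the erased bits are filled in. A violation must thus pass through the erased item, which the upper element knows nothing about. We use two copies of this gadget, facing in opposite directions.

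The upper element records which window was erased. As a result, we pay for the overlaps between windows on average, and not in the worst case. This is what keeps the matrices small.

Several ingredients come from earlier work. Our windows form a weak design in the sense of Raz, Reingold and Vadhan \cite{RRV}, a relaxation of the designs of Nisan and Wigderson \cite{NW}. Erasing a window is reminiscent of the puncturable sets used in private information retrieval \cite{CK}. Hiding violations behind shared random bits goes back to \cite{FLNRRS}. Palit and Yoshida \cite{PY} use two halves with exchanged roles and a shared random table in their lower bound for submodularity. Finally, as in the junta lower bounds of Chockler and Gutfreund \cite{CG} and Chen and Patel \cite{CP}, we handle adaptivity by making the answers identically distributed until the tester finds a hidden pair.\medskip

\noindent\textbf{Notation.} We write $[n]=\{1,\dots,n\}$, and $\log$ denotes the base-two logarithm. A pair $v\prec u$ is \emph{violated} by $f$ if $f(v)=1$ and $f(u)=0$. If $f$ violates $t$ pairwise disjoint pairs, then it is $(t/N)$-far from monotone, since one value in each pair must change. We use $H(\cdot)$ for Shannon entropy and $I(\cdot\,;\cdot)$ for mutual information.

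\section{Lower Bounds for Adaptive Monotonicity Testing}\label{sec:main}

Theorems~\ref{thm:constant} and~\ref{thm:poly} both follow from one statement that covers a range of $\eps$.

\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ such that the following holds for all $N$ and $\eps$ with $N^{-c}\le\eps\le 10^{-7}$. There is an $N$-element poset of height two on which every $\eps$-tester makes
\[
2^{\Omega\left(\sqrt{\log N\cdot\log(1/\eps)}\right)}
\]
queries.
\end{theorem}

The construction depends on integers $k$ and $g$ with $2^{100}\le g\le 2k$, which we choose in the proof of Theorem~\ref{thm:main}. We have not optimized any constants. Set
\[
Q=2^k,\qquad \Delta=\Big(1+\frac1g\Big)^{2k},\qquad M=\Big\lfloor\frac{Q}{8000\Delta}\Big\rfloor,\qquad m=Q^{1/8}.
\]
Since $\Delta\le e^{2k/g}\le\sqrt Q$, we have $M\ge Q/(16000\Delta)$. The case of constant $\eps$ corresponds to $g=\Theta(k)$, where $\Delta$ is a constant.

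Let $\calX=\{0,1\}^{2k\times g}$. A \emph{window} is a choice of one position in each of the $2k$ rows. We will fix windows $T_1,\dots,T_M$ and \emph{shifts} $c_1,\dots,c_M\in\{0,1\}^k$. For $x\in\calX$, let $x|_i\in\{0,1\}^{2k}$ be the string of entries of $x$ in $T_i$.

An \emph{item} is a pair $(i,y)\in[M]\times\{0,1\}^{2k}$. Its \emph{label} is $(y_1,\dots,y_k)\oplus c_i\in\{0,1\}^k$. For each index $i$ and label $\lambda$ there are exactly $Q$ items with that index and label, and we call them the \emph{cell} $(i,\lambda)$.

The \emph{key} $x^{-i}$ consists of the index $i$ together with the entries of $x$ outside $T_i$. There are $M|\calX|/Q^2$ keys. To every matrix and every key we associate a \emph{list} of items:
\begin{align*}
A(x)&=\big\{(j,x|_j): j\in[M]\big\},\\
B(x^{-i})&=\big\{(j,x'|_j): j\ne i,\ x'\in\calX \text{ agrees with $x$ outside } T_i\big\}.
\end{align*}
The list $B(x^{-i})$ depends only on the key and has size $\sum_{j\ne i}2^{|T_i\cap T_j|}$. By definition,
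\begin{equation}\label{eq:puncture}
A(x)\setminus\{(i,x|_i)\}\subseteq B(x^{-i}).
\end{equation}

We need the lists to be short on average, and no list should concentrate on a single label.

\begin{lemma}\label{lem:design}
The windows and shifts can be chosen so that:
\begin{enumerate}
\item[(i)] the average of $|B(x^{-i})|$ over all keys is at most $2\Delta M$; and
\item[(ii)] every list $A(x)$ or $B(x^{-i})$ contains at most $m$ items with any given label.
\end{enumerate}
\end{lemma}

A random choice works. We fix such a choice now and verify the lemma at the end of this section.

The poset $\calP_{k,g}$ has a lower level $L$ and an upper level $R$. An element of $L$ is a pair (matrix, key), and an element of $R$ is a pair (key, matrix). For all $x,z\in\calX$ and $i,j\in[M]$ such that the items $(i,x|_i)$ and $(j,z|_j)$ have the same label, we set
\begin{equation}\label{eq:order}
(x,\,z^{-j})\ \prec\ (x^{-i},\,z).
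\end{equation}
There are no other comparabilities. Note that $|L|=|R|=M|\calX|^2/Q^2$, so $|\calP_{k,g}|\le|\calX|^2=2^{4kg}$.

Following Yao's principle, we define distributions $\Dyes$ and $\Dno$ over functions $\bff:\calP_{k,g}\to\{0,1\}$. They differ only in the second step below.

\begin{enumerate}
\item For each item and each $b\in\{1,2\}$, independently declare the item \emph{$b$-marked} with probability $1/Q$.
\item For each label $\lambda$, draw an independent uniform bit $\theta_1(\lambda)$.
\begin{enumerate}
\item[] $\Dyes$: Set $\theta_2(\lambda)=1-\theta_1(\lambda)$.
\item[] $\Dno$: Set $\theta_2(\lambda)=\theta_1(\lambda)$.
\end{enumerate}
Call an item with label $\lambda$ \emph{$b$-live} if it is $b$-marked and $\theta_b(\lambda)=1$.
\item For $(x,z^{-j})\in L$, set $\bff(x,z^{-j})=1$ if and only if $A(x)$ contains a $1$-live item and $B(z^{-j})$ contains no $2$-marked item.
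\item For $(x^{-i},z)\in R$, set $\bff(x^{-i},z)=0$ if and only if $A(z)$ contains a $2$-live item and $B(x^{-i})$ contains no $1$-marked item.
\end{enumerate}

A tester can compare $\theta_1$ with $\theta_2$ only by finding two marked items with the same label. Lemma~\ref{lem:design}(ii) makes this difficult.

\begin{lemma}\label{lem:queries}
Let $\ALG$ be a randomized algorithm that makes at most $q$ adaptive queries. Then its acceptance probabilities under $\Dyes$ and $\Dno$ differ by at most $2q^2m^2/Q$.
\end{lemma}

\begin{proof}
We may assume that $\ALG$ is deterministic. The value of $\bff$ at an element is determined by the bits $\theta_b(\lambda)$, the $1$-marks on one list, and the $2$-marks on another. We answer a query by going through these two lists in a fixed order and revealing each relevant mark that has not been revealed before. When an item with label $\lambda$ turns out to be $b$-marked, we call this a \emph{hit} on $\lambda$ and also reveal $\theta_b(\lambda)$. The revealed information determines the answer to the query.

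Stop the process as soon as some label receives its second hit, before the corresponding bit is revealed. Until then, at most one of $\theta_1(\lambda)$ and $\theta_2(\lambda)$ has been revealed for each $\lambda$. Under both distributions, conditioned on the past, each newly revealed mark is present with probability $1/Q$ and each newly revealed bit is uniform. Thus the stopped process has the same law under $\Dyes$ and $\Dno$. The acceptance probabilities therefore differ by at most the probability of stopping.

Fix a label $\lambda$. By Lemma~\ref{lem:design}(ii), at most $2qm$ marks of items with label $\lambda$ are ever revealed. Each is a hit with conditional probability $1/Q$, so $\lambda$ receives two hits with probability at most
\[
\binom{2qm}{2}\frac1{Q^2}\le\frac{2q^2m^2}{Q^2}.
\]
A union bound over the $Q$ labels gives the lemma.
\end{proof}

We now check that a tester has to tell the two distributions apart.

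\begin{lemma}\label{lem:yes}
Every function in the support of $\Dyes$ is monotone.
\end{lemma}

\begin{proof}
Suppose that a pair as in \eqref{eq:order} is violated, and let $\lambda$ be the common label of $(i,x|_i)$ and $(j,z|_j)$. The lower element has value $1$, so $A(x)$ contains a $1$-live item. The upper element has value $0$, so $B(x^{-i})$ contains no $1$-marked item. By \eqref{eq:puncture}, the live item must be $(i,x|_i)$, and hence $\theta_1(\lambda)=1$. The same argument applied to $A(z)$ and $B(z^{-j})$ gives $\theta_2(\lambda)=1$. This is impossible under $\Dyes$.
\end{proof}

\begin{lemma}\label{lem:no}
With probability at least $0.94$, a function $\bff\sim\Dno$ violates at least $|\calP_{k,g}|/(640000\Delta)$ pairwise disjoint pairs.
\end{lemma}

\begin{proof}
Consider all triples $(x^{-i},z^{-j},\lambda)$ consisting of two keys and a label. Their number is
\[
\Big(\frac{M|\calX|}{Q^2}\Big)^2\cdot Q=|L|\cdot\frac MQ .
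\]
Call a triple \emph{good} if both of the following hold:
\begin{enumerate}
\item[(a)] the cell $(i,\lambda)$ has exactly one $1$-marked item, the cell $(j,\lambda)$ has exactly one $2$-marked item, and $\theta_1(\lambda)=1$;
\item[(b)] $B(x^{-i})$ has no $1$-marked item and $B(z^{-j})$ has no $2$-marked item.
\end{enumerate}
Given a good triple, fill the erased windows of the two keys with the strings of the two marked items from (a). This gives matrices $x$ and $z$. Both items have label $\lambda$, so $(x,z^{-j})\prec(x^{-i},z)$. Both items are live, because $\theta_2(\lambda)=\theta_1(\lambda)=1$. Together with (b), this shows that the pair is violated.

Distinct good triples give disjoint pairs. Indeed, by \eqref{eq:puncture} and (b), the item $(i,x|_i)$ is the only $1$-marked item of $A(x)$. Hence the lower element $(x,z^{-j})$ determines $i$ and $\lambda$, and so it determines the triple. Symmetrically, the upper element determines the triple.

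It remains to count good triples. A cell has exactly one $b$-marked item with probability $(1-1/Q)^{Q-1}\ge 1/e$, so each triple satisfies (a) with probability at least $1/(2e^2)>0.067$. For each label $\lambda$, consider the fraction of triples with that label that satisfy (a). These $Q$ fractions are independent and lie in $[0,1]$. By Hoeffding's inequality, their average is at least $0.06$ with probability at least $0.99$.

Every item is $b$-marked with probability $1/Q$. By a union bound and Lemma~\ref{lem:design}(i), the expected fraction of triples that fail (b) is at most
\[
2\cdot\frac{2\Delta M}{Q}\le\frac1{2000}.
\]
By Markov's inequality, this fraction is at most $0.01$ with probability at least $0.95$.

So with probability at least $0.94$, at least a $0.05$ fraction of the triples are good. Their number is then at least
\[
0.05\cdot|L|\cdot\frac MQ=|\calP_{k,g}|\cdot\frac{M}{40Q}\ge\frac{|\calP_{k,g}|}{640000\Delta}.\qedhere
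\]
\end{proof}

The three lemmas give the lower bound once $k$ and $g$ are chosen.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $s=\ln\frac{1}{3\cdot10^6\,\eps}$. Since $\eps\le10^{-7}$, we have $s\ge1$ and $s=\Theta(\log(1/\eps))$. Since $\eps\ge N^{-c}$, we have $s\le c\log N$. Set
\[
k=\Big\lfloor\tfrac15\sqrt{s\log N}\Big\rfloor,\qquad g=\Big\lceil\frac{2k}{s}\Big\rceil.
\]
If $c$ is small enough, then $k/s\ge2^{100}$. Hence $2^{100}\le g\le2k$ and $g\le4k/s$. Moreover $\Delta\le e^{2k/g}\le e^s$. These bounds give
\begin{equation}\label{eq:params}
2^{5kg}\le2^{20k^2/s}\le N\qquad\text{and}\qquad\frac1{640000\Delta}\ge4\eps.
\end{equation}

In particular $|\calP_{k,g}|\le N$. Take as many disjoint copies of $\calP_{k,g}$ as fit into $N$ elements, and add isolated elements to reach exactly $N$. The copies cover at least half of this poset. Put the same function $\bff$ on every copy and the value $0$ on the isolated elements. A query to the resulting function can be answered with at most one query to $\bff$.

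By Lemma~\ref{lem:yes}, the resulting function is monotone when $\bff\sim\Dyes$. By Lemma~\ref{lem:no} and \eqref{eq:params}, it is $\eps$-far from monotone with probability at least $0.94$ when $\bff\sim\Dno$. So the acceptance probabilities of any $\eps$-tester under the two distributions differ by at least
\begin{equation}\label{eq:gap}
\frac23-\frac13-0.06>0.27.
\end{equation}
If the tester makes $q$ queries, Lemma~\ref{lem:queries} gives $2q^2/Q^{3/4}>0.27$. Therefore
\[
q>\frac{Q^{3/8}}3=2^{\Omega(k)}=2^{\Omega\left(\sqrt{\log N\cdot\log(1/\eps)}\right)}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:constant} and~\ref{thm:poly}]
Theorem~\ref{thm:constant} is the case of constant $\eps$. Taking $\eps=N^{-\eta}$ with $\eta\le c$ gives a lower bound of $N^{a\sqrt\eta}$ for an absolute constant $a>0$. We may assume that $a^2\le 4c$. Testers with $O(N^\beta\eps^{-C})$ queries would then force $\beta+C\eta\ge a\sqrt\eta$. The choice $\eta=a^2/(4C^2)\le c$ yields $\beta\ge a^2/(4C)$.
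\end{proof}

We close the section with the construction of the windows and shifts. Part (i) is the weak design property of \cite{RRV}, in averaged form.

\begin{proof}[Proof of Lemma~\ref{lem:design}]
Choose the windows independently and uniformly. For $i\ne j$, the overlap $|T_i\cap T_j|$ is binomial with parameters $2k$ and $1/g$, so
\[
\E\big[2^{|T_i\cap T_j|}\big]=\Big(1+\frac1g\Big)^{2k}=\Delta.
\]
By Markov's inequality, (i) holds with probability at least $1/2$. Also, since $g\ge2^{100}$,
\[
\Pr\big[|T_i\cap T_j|\ge k/20\big]\le2^{2k}g^{-k/20}\le Q^{-3}.
\]
There are fewer than $Q^2$ pairs of windows. We can therefore fix windows that satisfy (i) and whose pairwise overlaps are all below $k/20$. Every list then has at most $Q^{1/20}$ items with any given index.

Now choose the shifts independently and uniformly. The lists themselves do not depend on this choice. Fix a list and a label $\lambda$, and let $X_j$ indicate that the list contains an item with index $j$ and label $\lambda$. The variable $X_j$ depends only on $c_j$, and $\Pr[X_j=1]\le Q^{1/20}/Q$. Thus $X=\sum_jX_j$ is a sum of independent indicators with mean at most $Q^{1/20}$. Let $t=Q^{3/40}$, so that $t\ge2eQ^{1/20}$. A Chernoff bound gives
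\[
\Pr[X\ge t]\le\Big(\frac{eQ^{1/20}}t\Big)^t\le2^{-t}.
\]
The number of pairs of a list and a label is at most $2Q^2|\calX|\le 2Q^2\cdot 2^{4k^2}$, which is less than $2^t$. So for some choice of shifts, $X<t$ for all of these pairs. Each list then has at most $t\cdot Q^{1/20}=m$ items with any given label, which is (ii).
\end{proof}

\section{Lower Bounds for Sparse Posets and Quantum Testers}\label{sec:ext}

The elements of $\calP_{k,g}$ have many neighbors, and the proof of Lemma~\ref{lem:queries} is classical. Neither feature is needed. A quantum tester accesses $f$ through the usual oracle $|v,b\rangle\mapsto|v,b\oplus f(v)\rangle$.

\begin{theorem}\label{thm:ext}
The lower bound of Theorem~\ref{thm:main} also holds for quantum testers. For both randomized and quantum testers, it remains true with ``height two'' replaced by ``Hasse diagram of maximum degree three''.
\end{theorem}

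The only new ingredient is a quantum version of Lemma~\ref{lem:queries}, proved in Section~\ref{sec:quantum}.

\begin{lemma}\label{lem:quantum}
The acceptance probabilities of a $q$-query quantum algorithm under $\Dyes$ and $\Dno$ differ by at most $64q^4m^4/Q$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:ext}]
Repeat the proof of Theorem~\ref{thm:main} with Lemma~\ref{lem:quantum} in place of Lemma~\ref{lem:queries}. By \eqref{eq:gap} we get $64q^4/\sqrt Q>0.27$, so $q>Q^{1/8}/4=2^{\Omega(k)}$.

For the second statement, note that each element of $\calP_{k,g}$ has exactly $d=MQ$ neighbors. For example, a neighbor of $(x,z^{-j})$ is specified by an index $i$ and by an item of index $j$ that has the label of $(i,x|_i)$. Replace each element by a chain of $2d$ elements. For each pair $v\prec u$, add one relation from the upper half of the chain of $v$ to the lower half of the chain of $u$. Do this so that each chain element is used at most once, and take the transitive closure. The Hasse diagram of the new poset has maximum degree three. Its size is $2d\,|\calP_{k,g}|\le 2Q^2\cdot 2^{4kg}\le2^{5kg}$, which is at most $N$ by \eqref{eq:params}.

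Extend $\bff$ to be constant on each chain. A monotone function stays monotone. A violated pair $v\prec u$ yields $d$ disjoint violated pairs, obtained by matching the lower half of the chain of $v$ with the upper half of the chain of $u$. So the relative number of disjoint violated pairs drops by a factor of two. Padding to exactly $N$ elements costs at most another factor of two, and \eqref{eq:params} allows for both. A query to the new function is again a single query to $\bff$.
\end{proof}

\subsection{Quantum Indistinguishability}\label{sec:quantum}

We use two standard facts. First, the acceptance probability of a $q$-query quantum algorithm is a polynomial of degree at most $2q$ in the values of the input function \cite{BBCMW}. Second, by A.~A.~Markov's inequality, a real polynomial $P$ of degree at most $D$ satisfies
\[
\max_{[0,1]}|P'|\le2D^2\max_{[0,1]}|P|.
\]

\begin{proof}[Proof of Lemma~\ref{lem:quantum}]
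Pass from $\Dyes$ to $\Dno$ in $Q$ steps, switching one label at a time from the rule $\theta_2=1-\theta_1$ to the rule $\theta_2=\theta_1$. Consider the step that switches the label $\lambda$.

For $p_1,p_2\in[0,1]$, modify the two distributions at this step so that items with label $\lambda$ are $b$-marked with probability $p_b$ instead of $1/Q$. Let $E(p_1,p_2)$ be the difference between the two resulting acceptance probabilities. Then $|E|\le1$ on $[0,1]^2$, and we want to bound $E(1/Q,1/Q)$.

By Lemma~\ref{lem:design}(ii), each value of $\bff$ depends on at most $m$ of the $1$-marks with label $\lambda$ and on at most $m$ of the $2$-marks with label $\lambda$. Fix all other randomness. The acceptance probability is then a multilinear polynomial of degree at most $D=2qm$ in each of these two groups of marks. Taking expectations shows that $E$ is a polynomial of degree at most $D$ in each of $p_1$ and $p_2$.

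If $p_1=0$, then no item with label $\lambda$ is $1$-marked, so $\bff$ does not depend on $\theta_1(\lambda)$. The bit $\theta_2(\lambda)$ is uniform under both rules. Hence $E(0,p_2)=0$, and in the same way $E(p_1,0)=0$.

Markov's inequality in the first variable gives $|E(p_1,p_2)|\le2D^2p_1$ on $[0,1]^2$. Applying it again in the second variable gives
\[
|E(p_1,p_2)|\le4D^4p_1p_2.
\]
Each step therefore changes the acceptance probability by at most $4D^4/Q^2$. The total over all $Q$ steps is at most $4D^4/Q=64q^4m^4/Q$.
\end{proof}

\section{Barriers to Stronger Lower Bounds}\label{sec:barriers}

The main remaining question is the true worst-case complexity for constant $\eps$. Does the $N^{\Omega(1/\log\log N)}$ bound of \cite{FLNRRS} hold for adaptive testers? Or can every poset be tested with $2^{\tilde O(\sqrt{\log N})}$ adaptive queries?

A sharper analysis of our distributions cannot give much more. A function in the support of $\Dyes$ is described by $\poly(Q)$ bits. One can therefore distinguish $\Dyes$ from $\Dno$ by drawing $\poly(Q)$ random elements and checking whether some such function agrees with the answers.

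One might instead try to replace matrices and windows by a more compact structure. Our construction relies on three features of a random matrix, its erased item and its key. The list of the key contains every other item of the matrix. This list is on average only $O(\Delta)$ times longer than that of the matrix, which keeps the distance at $\Omega(1/\Delta)$. Finally, given the key, the erased item has at least $\log M+k$ bits of entropy, which leaves room for a $k$-bit label. These three features already force the size that we obtained.

\begin{lemma}\label{lem:barrier}
Let $\bA$ be a random set of exactly $M$ items, let $\be$ be a uniformly random member of $\bA$, and let $\bK$ be a random variable that determines a set $B(\bK)\supseteq\bA\setminus\{\be\}$. Suppose that
\[
\E|B(\bK)|\le\Gamma M\qquad\text{and}\qquad H(\be\mid\bK)\ge\log M+k,
\]
where $\Gamma\ge1$ and $k$ is an integer with $1\le k\le M/2$. Then
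\[
H(\bA)\ge\frac{k^2}{2\log(2\Gamma)}.
\]
\end{lemma}

The proof is in the appendix. In our construction $\Gamma=2\Delta$ and $H(\bA)\le\log|\calX|=2kg$, which is $O(k^2/\log(2\Gamma))$. So no other choice of gadget with these three features improves the exponent in Theorem~\ref{thm:main} by more than a constant factor. A stronger bound would need a different mechanism, for instance one in which the marks of different items are correlated.

\appendix
\section{Missing Proof from Section~\ref{sec:barriers}}

\begin{proof}[Proof of Lemma~\ref{lem:barrier}]
Let $\delta=\log(2\Gamma)\ge1$ and $J=\lceil k/\delta\rceil\le M/2$. Sample $\be_1,\dots,\be_J$ from $\bA$ uniformly without replacement, and write $\be_{<j}=(\be_1,\dots,\be_{j-1})$.

Fix $j\le J$. The pair $(\bA,\be_j)$ has the same law as $(\bA,\be)$. Draw $\bK$ from its conditional law given this pair, conditionally independently of $\be_{<j}$. All entries of $\be_{<j}$ lie in $B(\bK)$, so Jensen's inequality gives
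\[
H(\be_{<j}\mid\bK)\le(j-1)\log(\Gamma M).
\]
On the other hand,
\[
H(\be_{<j}\mid\bK,\be_j)\ge H(\be_{<j}\mid\bK,\be_j,\bA)=\sum_{i=1}^{j-1}\log(M-i)\ge(j-1)\log(M/2).
\]
Subtracting, we get $I(\be_j;\be_{<j}\mid\bK)\le(j-1)\delta$. Therefore
\[
H(\be_j\mid\be_{<j})\ge H(\be_j\mid\be_{<j},\bK)\ge\log M+k-(j-1)\delta.
\]
Since $H(\be_j\mid\be_{<j},\bA)\le\log M$, it follows that $I(\bA;\be_j\mid\be_{<j})\ge k-(j-1)\delta$. By the chain rule,
\[
H(\bA)\ge\sum_{j=1}^J\big(k-(j-1)\delta\big)\ge\int_0^{k/\delta}(k-t\delta)\,dt=\frac{k^2}{2\delta}.\qedhere
\]
\end{proof}

\end{document}
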